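# The weakly prudent walk in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heydenreich, Taggi and Torri proved that the weakly prudent walk converges to Brownian motion under diffusive scaling in dimensions $d\ge6$, and conjectured that the upper critical dimension is five. We extend their invariance principle to $d=5$, where the scaling is no longer diffusive. For small interaction strength, the mean-square displacement is asymptotic to a constant times $n(\log n)^{2/5}$, and the partition function to a constant times $\mu^n(\log n)^{1/2}$. The proof is an induction on the memory of the interaction and does not use the lace expansion.

## 1. Introduction

Let $w$ be an $n$-step nearest-neighbour walk on $\mathbb Z^d$ from the origin, with steps $\omega_t=w(t)-w(t-1)$. Call a pair $0\le s<t\le n$ a *sight* if $w(s)-w(t)\in\mathbb N_0\,\omega_t$. For $\lambda\in[0,1]$ put
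$$\varphi(\omega)=(1-\lambda)^{\#\{\text{sights}\}},\qquad c_n=\sum_\omega\varphi(\omega),\qquad \mathsf P_n=\varphi/c_n,\qquad \mu=\lim_n c_n^{1/n}.$$
This is the weakly prudent walk of [HTT]. The case $\lambda=1$ is the uniform prudent walk.

**Known results.** Suppose that $d\ge6$ and $\lambda$ is small, or that $\lambda=1$ and $d$ is large. Heydenreich, Taggi and Torri [HTT] proved that then $c_n\sim A\mu^n$, and that $w(\lfloor nt\rfloor)/\sqrt n$ converges to a Brownian motion. They also proved finiteness of the critical prudent bubble
$$\mathsf B=\sup_y\frac1d\sum_{x\ne y:\ x-y\text{ on a coordinate axis}}(G*G)(x),\qquad G(x)=\sum_n\mu^{-n}c_n\mathsf P_n(w(n)=x).$$
They conjectured that the upper critical dimension is exactly five [HTT, §2.6]. In $d=2$, scaling limits are known for the kinetic [BFV] and uniform [PST] prudent walks. I know of no previous scaling limit for this model with $\lambda>0$ in dimensions $3$, $4$ or $5$.

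**New result.** Put $\kappa=25/(4\pi^2)$ and $\Lambda(n)=1+\kappa\lambda\log n$.

**Theorem.** *Let $d=5$. There is $\lambda_0>0$ such that for each $\lambda\in(0,\lambda_0)$ there are $A_\lambda,D_\lambda\in(0,\infty)$ with the following properties.*

1. *$c_n\sim A_\lambda\,\mu^n\Lambda(n)^{1/2}$.*
2. *$\mathsf E_n|w(n)|^2\sim D_\lambda\, n\,\Lambda(n)^{2/5}$.*
3. *Under $\mathsf P_n$, the process*
$$\Big(\tfrac15D_\lambda\, n\,\Lambda(n)^{2/5}\Big)^{-1/2}w(\lfloor nt\rfloor),\qquad 0\le t\le1,$$
*converges in law in the Skorokhod space to standard Brownian motion in $\mathbb R^5$.*
4. *$\mathsf B=\infty$.*

*Moreover, $A_\lambda,D_\lambda\to1$ as $\lambda\downarrow0$.*

Together with [HTT], this shows that for small $\lambda$, five is the largest dimension in which mean-field behaviour fails. It thus proves their conjecture for the weakly prudent walk. Nothing is claimed about $\lambda=1$ or about $d\le4$.

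**Outline.** We penalise only sights with $t-s\le\tau=2^j$ and follow three quantities as $\tau$ doubles:

- the amplitude $a$ of the partition function;
- the diffusivity $\nu$;
- the probability $q$ that a penalised sight is the first in its cluster.

With $u=\lambda q/(8\pi^2\nu^2)$, we show that $(\log a,\log\nu,\log q)$ changes by $(1,\frac45,-\frac25)\,u\log2$, up to a summable error. It follows that $u\sim1/(2\log\tau)$, which gives the exponents.

Two features make the errors manageable. First, cutting the walk into independent pieces costs only a power of $j$, while correlations at a large multiple of $\tau$ are bounded by a much higher power of $1/j$. Second, $\lambda/\nu^2=O(j^{-4/5})$. A crude bound for two separate sights is therefore about $j^{-8/5}$, which is negligible against $qu\asymp j^{-6/5}$.

Induction on the memory goes back to Brydges and Spencer [BS]. Deriving logarithmic corrections from the flow of a marginal coupling is the standard renormalisation-group scheme; see [BI, BBS] for four-dimensional self-avoiding models. Decomposing according to the first intersection is classical for random walks [L]. We use no theorem from these works or from [HTT].

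## 2. Finite memory and the induction hypotheses

A *word* is a finite sequence of steps in $\{\pm e_1,\dots,\pm e_5\}$. An interval $I=(s,t]$ is a set of step indices. We write $w(I)=w(t)-w(s)$, and $\operatorname{diam}I$ for the diameter of $\{w(s),\dots,w(t)\}$.

From now on $d$ denotes a codimension. A *flat of codimension $d$* is a point of $\mathbb Z^5$ if $d=5$, and an axis-parallel lattice line if $d=4$. For $k\in\mathbb R^5$, let $|k|_*$ be the distance from $k$ to $2\pi\mathbb Z^5\cup((\pi,\dots,\pi)+2\pi\mathbb Z^5)$.

### 2.1 The transfer kernel

A *level* is a number $\tau=2^j$. Define $\varphi_\tau$, $c_n^\tau$, $P_n^\tau$ and $\mu_\tau$ as above, but counting only sights with $t-s\le\tau$. We drop the level from the notation when it is fixed. Put
$$\Phi(\omega)=\mu_\tau^{-|\omega|}\varphi_\tau(\omega),\qquad Z_n=\sum_{|\omega|=n}\Phi(\omega).$$
Whether $(s,t)$ is a sight depends only on the steps in $(s,t]$. Hence, for concatenations of words,
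$$\Phi(AB)\le\Phi(A)\Phi(B),\qquad \Phi(AVB)=\frac{\Phi(AV)\Phi(VB)}{\Phi(V)}\quad\text{if }|V|\ge\tau. \tag{2.1}$$
Submultiplicativity gives $Z_n\ge1$ and $\mu_\tau\downarrow\mu$.

For $n\ge\tau$ and possibly empty words $A,B$, set
$$Z_n(A,B)=\sum_{|\omega|=n}\frac{\Phi(A\omega B)}{\Phi(A)\Phi(B)}\le Z_n .$$
Let $P_{A,B}$ be the probability measure proportional to the summand. These objects depend only on the last $\tau$ letters of $A$ and the first $\tau$ letters of $B$.

By (2.1) there is a Markov property. Given the steps outside some intervals separated by at least $\tau$ steps, the words in those intervals are independent, with laws of the form $P_{A,B}$. Also
$$Z_{n+\tau+n'}(A,B)=\sum_{|V|=\tau}Z_n(A,V)\Phi(V)Z_{n'}(V,B). \tag{2.2}$$

We always take $\lambda\le1/2$, so the transfer matrix on words of length $\tau$ is primitive. By the Perron–Frobenius theorem,
$$Z_n(A,B)\to a\,\ell(A)r(B),\qquad a=a_\tau\ge1,\quad 0<\ell,r\le1,\quad \ell(\emptyset)=r(\emptyset)=1.$$
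Far from both ends, $P_N$ converges to a stationary measure $P_\infty$, with $P_\infty(V)=a\,r(V)\Phi(V)\ell(V)$ for $|V|\ge\tau$. All these objects respect the lattice symmetries.

Define
$$\delta_n=\sup_{A,B}|Z_n(A,B)-a\ell(A)r(B)|,$$
$$\Gamma_n=\sup_{A,A',B,B'}|Z_n(A,B)Z_n(A',B')-Z_n(A,B')Z_n(A',B)|.$$
Taking limits in (2.2) gives, with sums over $|V|=\tau$,
$$\sum_VZ_n(A,V)\Phi(V)\ell(V)=\ell(A),\qquad \sum_Vr(V)\Phi(V)Z_n(V,B)=r(B),\qquad a\sum_Vr(V)\Phi(V)\ell(V)=1.$$
Consequently
$$\delta_{n+\tau+n'}\le Z_\tau\delta_n\delta_{n'},\qquad \delta_n\le aZ_\tau^2\,\Gamma_n. \tag{2.3}$$
The first bound holds because the kernels $Z_n-a\ell r$ also satisfy (2.2). For the second, multiply the minor by $r(A')\Phi(A')\Phi(B')\ell(B')$ and sum over $|A'|=|B'|=\tau$. The result is $Z_n(A,B)/a-\ell(A)r(B)$.

### 2.2 The running quantities

Let
$$\nu_\tau=\lim_{n\to\infty}\frac{E^\tau_\infty|w(n)|^2}{5n},\qquad R_\tau^2=\tau\Lambda(\tau)^{2/5}.$$
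Order $\mathbb Z^2$ lexicographically by $\prec$, and use the sup norm on it.

Consider two two-sided walks $w,w'$ with $w(0)=w'(0)=0$. Mark each point of $\mathbb Z^2$ independently with probability $\lambda$. For a unit step $e$, let $F_e^m$ be the event that $\omega'_0=e$ and there is no marked $(s,t)\prec(0,0)$ with
$$|s|,|t|\le m,\qquad \omega'_t=e,\qquad w(s)-w'(t)\in\mathbb Ze .$$
This event uses only the steps numbered $-m,\dots,m$ of each walk. We call these steps the *$m$-window* at time $0$, and define windows at other times by translation. With $w,w'$ independent and of law $P_\infty^\tau$, put
$$q_\tau=10\,\mathbb P(F_{e_1}^\tau)\le1,\qquad u_\tau=\frac{\lambda q_\tau}{8\pi^2\nu_\tau^2}.$$

### 2.3 The hypotheses

Fix $M=10^5$ and $p=10^6$. An absolute constant $C_0$ is chosen after Lemma 3. The hypotheses at level $\tau=2^j$, with $R=R_\tau$, are as follows.

**(H1)** $Z_n\le j$ for all $n$, and $\delta_n\le j^{-100n/(M\tau)}$ for $n\ge M\tau$.

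**(H2)** For every $N$ and every $I\subset(0,N]$ with $|I|\le\tau$,
$$E_N|w(I)|^2\le3R^2,\qquad \|\operatorname{diam}I\|_{L^p(P_N)}\le C_0R.$$

**(H3)** $P_\tau(w(\tau)\in S)\le jR^{-d}$ for each flat $S$ of codimension $d$. Also $E_\infty|\chi(k)|\le\frac12$ when $|k|_*\ge10/R$, where
$$\chi(k)=E_\infty\big[e^{ik\cdot w(\tau)}\,\big|\,\text{steps outside }(0,\tau]\big].$$

**(H4)** $\log(c_N^{\tau/2}/c_N^\tau)\le j^{-3/4}N/\tau$ for all $N$.

**(H5)** $|\log(\nu_\tau/\nu_{\tau/2})|$ and $|\log(q_\tau/q_{\tau/2})|$ are at most $j^{-3/4}$, and
$$a_\tau\Lambda(\tau)^{-1/2},\quad 5\nu_\tau\Lambda(\tau)^{-2/5},\quad q_\tau\Lambda(\tau)^{1/5}\ \in[\tfrac12,2].$$

We will prove these for all $j\ge j_0$, where $j_0$ is any sufficiently large integer and $\lambda\le\lambda_0(j_0)$. Throughout, $j$ is large. The constants $c,C$, and those implicit in $O(\cdot)$, do not depend on $\lambda$, $j$ or $j_0$.

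Since $\Lambda(\tau)\le j$ and $\lambda/\Lambda(\tau)\le C/j$, hypothesis (H5) implies
$$\nu\tau\asymp R^2,\qquad a\le2j^{1/2},\qquad q\ge\tfrac12j^{-1/5},\qquad \lambda\nu^{-2}\le Cj^{-4/5},\qquad u\le C/j. \tag{2.4}$$

If (H4) holds at all levels in $(\sigma,\tau]$, where $\sigma=2^i$, then
$$P_N^\tau\le\frac{c_N^\sigma}{c_N^\tau}P_N^\sigma,\qquad \max\Big\{\frac{c_N^\sigma}{c_N^\tau},\Big(\frac{\mu_\sigma}{\mu_\tau}\Big)^N\Big\}\le\exp(i^{-3/4}N/\sigma). \tag{2.5}$$

Finally, the bound on $\delta_n$ in (H1) follows from
$$Z_\tau\le j,\qquad \delta_n\le j^{-500}\quad\text{for }M\tau\le n\le3M\tau. \tag{2.6}$$
Indeed, for $n\ge M\tau$ write $n+\tau=\sum_{i=1}^m(n_i+\tau)$ with $n_i\in[M\tau,3M\tau]$. Then $m\ge n/(4M\tau)$, and (2.3) gives $\delta_n\le j^{-499m}$.

## 3. Estimates at one level

In this section $\tau=2^j$ is fixed. Given disjoint intervals in $(0,N]$, their *gaps* are the nonempty components of the complement, including those at the ends.

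**Lemma 1 (changing gaps).** *Assume (H1). Take at most three intervals, each of length at least $\tau$, which are mutually non-adjacent and whose gaps all have length at least $M\tau$. Change the gap lengths to any other values in $[M\tau,\infty]$. Then the probability of seeing given words $V_i$ in the intervals changes by at most $j^{-80}\prod_iP_{|V_i|}(V_i)$.*

*Proof.* By (2.1), the probability is $Z_N^{-1}\prod_i\Phi(V_i)$ times one factor $Z_n(\cdot,\cdot)$ for each gap. There are at most four such factors. Each is at most $j$ and changes by at most $2j^{-100}$. The denominator $Z_N\ge1$ also changes by at most $2j^{-100}$. Now use $\Phi(V)\le jP_{|V|}(V)$. ∎

We record a consequence. Let $F\ge0$ depend on an interval of at most $2\tau$ steps. Then for every $N$ there are $N',N''\le3M\tau$ such that, for suitable translates of that interval,
$$E_NF\le E_{N'}F+j^{-80}E_{N''}F. \tag{3.1}$$
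This is trivial if $N\le3M\tau$. Otherwise enlarge the interval to length $2\tau$, absorb any gap shorter than $M\tau$, and shorten the other gaps to $M\tau$.

Call $(A,B)$ *good* if $\ell(A),r(B)\ge j^{-20}$. In particular $(\emptyset,\emptyset)$ is good. For $|V|\ge\tau$ define
$$Q(V)=a\,(r(V)+j^{-50})\,\Phi(V)\,(\ell(V)+j^{-50}).$$
Under (H1), this measure satisfies $P_\infty\le Q\le P_\infty+3j^{-48}P_{|V|}$. It is invariant under $V\mapsto-V$.

**Lemma 2 (decoupling).** *Assume (H1), and let $(A,B)$ be good. Take $m\le j$ intervals of length at least $\tau$ in $(0,n]$, separated from each other and from both ends by at least $M\tau$ steps. Their joint law under $P_{A,B}$ is at most $(1+3j^{-30})\bigotimes Q$. It is within $Cj^{-30}$ of $\bigotimes P_\infty$ in total variation.*

*Proof.* The joint probability is
$$\frac{Z(A,V_1)\Phi(V_1)Z(V_1,V_2)\cdots\Phi(V_m)Z(V_m,B)}{Z_n(A,B)}.$$
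Each factor $Z(V,V')$ is at most $a(\ell(V)+j^{-50})(r(V')+j^{-50})$. The denominator is at least $(1-j^{-60})a\ell(A)r(B)$. This gives the first claim. The dominating measure also dominates $\bigotimes P_\infty$ and has mass $1+O(j^{-30})$, which gives the second. ∎

**Lemma 3 (moments).** *Assume (H1) and (H2). Let $|I|\le h\tau$, with $1\le h\le j$. Under any $P_N$, and under $P_\infty$,*
$$\|\operatorname{diam}I\|_p\le C_1R\,(h^{1/2}+C_0h^{1/p}),\qquad E|w(I)|^2=5\nu|I|+O(R^2), \tag{3.2}$$
*where $C_1$ depends only on $M$ and $p$. Put $v_N=E_N|w(N)|^2$. If $N\in[10M\tau,j\tau]$ is a multiple of $\tau$, then*
$$v_{2N}-v_N=5\nu N+O(j^{-70}R^2). \tag{3.3}$$

*Proof.* Cut $I$ into blocks of length $\tau$ and at most one shorter block. Use (H2) directly on the short block and on the $O(M)$ blocks near the ends of $(0,N]$. Split the other blocks into $M+1$ classes to which Lemma 2 applies.

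The law of each class is at most twice that of independent symmetric blocks. Their displacements $Y_i$ satisfy $E|Y_i|^2\le6R^2$ and $E|Y_i|^p\le2(C_0R)^p$. The inequalities of Rosenthal [R] and Doob give
$$\Big\|\max_m\Big|\sum_{i\le m}Y_i\Big|\Big\|_p\le C_p\Big[\Big(\sum E|Y_i|^2\Big)^{1/2}+\Big(\sum E|Y_i|^p\Big)^{1/p}\Big].$$
The largest block diameter has $L^p$ norm at most $(h+1)^{1/p}C_0R$. This proves the first bound.

Next let blocks $J<J'$ be separated by $n\ge M\tau$ steps. The words $A,B$ on the two sides of this separation have law $\Phi(A)Z_n(A,B)\Phi(B)/Z_N$. The term $a\ell(A)r(B)$ contributes nothing to $E[w(J)\cdot w(J')]$, by the symmetry $A\mapsto-A$. Thus
$$|E[w(J)\cdot w(J')]|\le3j^2R^2\delta_n.$$
So, at a cost $O(j^{-90}R^2)$ per block, we may retain only $E[w(J)\cdot w(J^+)]$. Here $J^+$ consists of $J$ and up to $M$ blocks on each side.

Except for the first and last $2M+1$ blocks, Lemma 1 identifies this term with its stationary value up to $O(j^{-80}R^2)$. The stationary value is $5\nu\tau+O(j^{-90}R^2)$. Each exceptional term is $O(R^2)$, which proves the second bound. The exceptional terms in $v_N$ and $v_{2N}$ agree up to $O(j^{-80}R^2)$, again by Lemma 1. This proves (3.3). ∎

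Now fix $C_0\ge2C_1$ so large that simple random walk satisfies $\|\operatorname{diam}I\|_p\le\frac12C_0|I|^{1/2}$.

Define the lattice Gaussian
$$g_n(x)=2(2\pi\nu n)^{-5/2}e^{-|x|^2/(2\nu n)}\,\mathbf 1\{x_1+\dots+x_5\equiv n \bmod 2\}.$$

**Lemma 4 (local limit theorem).** *Assume (H1)–(H3) and (H5). Let $n=h\tau$ be an integer, with $j^{1/1000}\le h\le j$. Let $(A,B)$ be good, and let $f$ be the law of $w(n)$ under $P_{A,B}$. Then*
$$|\hat f(k)|\le e^{-\nu n|k|_*^2/2}+Ch^{-1/8},\qquad f(x)\le C(\nu n)^{-5/2}.$$
*For every axis-parallel lattice line $L$,*
$$\sum_{x\in\mathbb Z^5}|f-g_n|(x)\le Ch^{-1/10},\qquad \sum_{x\in L}|f-g_n|(x)\le Ch^{-1/10}(\nu n)^{-2}. \tag{3.4}$$

*Proof.* **Small frequencies.** We use Bernstein's blocks. Cut $(0,n]$ into $\lfloor h^{1/2}\rfloor$ large blocks of nearly equal length, alternating with small blocks of length $M\tau$. Put a small block at each end. Write $\xi=Rh^{1/2}k$.

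Goodness gives $P_{A,B}\le2j^{41}P_n$. By (H2), an end block has displacement exceeding $Rh^{1/4}$ with probability at most $Cj^{41}h^{-p/4}\le j^{-30}$.

By Lemma 2, the other small blocks are within $Cj^{-30}$ of independent symmetric blocks, whose sum has $L^2$ norm $O(Rh^{1/4})$. Deleting all small blocks therefore changes $\hat f(k)$ by $O((1+|\xi|)h^{-1/4})$.

The large blocks are within $Cj^{-30}$ of independent stationary blocks. By Lemma 3 and lattice symmetry, these are centred, have third moments $O(R^3h^{3/4})$, and have total covariance $(\nu n+O(R^2h^{1/2}))\,\mathrm{Id}$. Replacing them one at a time by Gaussians yields
$$|\hat f(k)-e^{-\nu n|k|^2/2}|\le C(1+|\xi|^3)h^{-1/4}. \tag{3.5}$$
Translating $k$ by $(\pi,\dots,\pi)$ multiplies $\hat f$ by $(-1)^n$. We use (3.5) and this symmetry where $Rh^{1/2}|k|_*\le h^{1/100}$.

**Other frequencies.** Choose $m\ge h/(2M)$ intervals of length $3\tau$, spaced as in Lemma 2, and condition on everything outside their middle thirds. For $|V|=3\tau$, let $\chi_V$ be the characteristic function of the middle displacement given the outer thirds. The Markov property and Lemma 2 give
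$$|\hat f(k)|\le2\psi(k)^m,\qquad \psi(k)=\sum_VQ(V)|\chi_V(k)|.$$

Every characteristic function satisfies $1-|\chi(2k)|^2\le4(1-|\chi(k)|^2)$. Doubling a small $k$ until (H3) applies, we obtain
$$\psi(k)\le1-c\min(R^2|k|_*^2,1)+3j^{-48}.$$
Hence $\psi(k)^{m-2}\le\exp(-ch^{1/50})$ where $Rh^{1/2}|k|_*>h^{1/100}$.

Let $\mathbb T^d$ be the full torus if $d=5$, and the subtorus on which one coordinate vanishes if $d=4$. Use Cauchy–Schwarz and Parseval, and then $Q\le4a\Phi$, (2.1) and (H3). With $S$ ranging over flats of codimension $d$, this gives
$$\int_{\mathbb T^d}\psi^2\le Ca\sum_{|V_-|=|V_+|=\tau}\ \max_S\sum_{|\omega|=\tau,\ w(\tau)\in S}\Phi(V_-\omega V_+)\le Cj^5R^{-d}.$$
Since $h\ge j^{1/1000}$, these frequencies contribute at most $h^{-1}(\nu n)^{-d/2}$ to $\int_{\mathbb T^d}|\hat f|$.

**Conclusion.** The bound on $\hat f$ follows. Fourier inversion on $\mathbb T^d$, with Poisson summation for the Gaussian, gives
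$$|f(S)-g_n(S)|\le Ch^{-1/8}(\nu n)^{-d/2}$$
for each flat $S$ of codimension $d$. For (3.4), use
$$\sum|f-g_n|=\sum(f-g_n)+2\sum(g_n-f)_+ .$$
The first sum on the right is controlled by normalisation or by the case $d=4$. In the second, use the case $d=5$ for $|x|\le(\nu n)^{1/2}\log h$, and the Gaussian tail elsewhere. ∎

**Lemma 5 (hitting a flat).** *Assume (H1)–(H3) and (H5). Let $I\subset(0,N]$ have length $n$ as in Lemma 4, and let $A,B$ be the words to its left and right. Then $P_N((A,B)\text{ is not good})\le j^{-10}$. If an event $E$ and a flat $S$ of codimension $d$ are determined by $(A,B)$, then*
$$P_N(E,\ w(I)\in S)\le C(\nu n)^{-d/2}\big(P_N(E)+j^{-10}\big).$$
*If $E$ depends only on $A$, the term $j^{-10}$ may be replaced by $P_{|A|}(E)$, and similarly for $B$.*

*Proof.* Lemma 4 handles good pairs. For any other pair, $Z_n(A,B)\le2j^{-19}$, which gives the first claim.

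For such a pair, cut $I$ into three parts, with the middle one of length $\tau$ and the others of length at least $M\tau$. Discard the interactions between the parts. By (H1) and (H3),
$$\sum_{\omega:\,w(I)\in S}\Phi(A\omega B)\le2j^{-19}\cdot j^2R^{-d}\cdot j\,\Phi(A)\Phi(B)\le2j^{-14}R^{-d}P_{|A|}(A)P_{|B|}(B).$$
Sum over $(A,B)\in E$ and use $R^{-d}\le j^{5/2}(\nu n)^{-d/2}$. ∎

**Lemma 6 (stability of windows).** *Assume (H1) at levels $\tau$ and $2\tau$, and (H4) at level $2\tau$. Take at most three intervals in $(0,N]$, each of length at most $3\tau$. Their joint laws under $P_N^\tau$ and $P_N^{2\tau}$ differ by at most $Cj^{-3/4}$ in total variation, uniformly in $N$.*

*Proof.* If $N=O(\tau)$, use (2.5). Otherwise enlarge the intervals to length at least $2\tau$ and fill every gap shorter than $2M\tau$. By Lemma 1, at both levels we may shorten the remaining gaps to $2M\tau$. The total length is then $O(\tau)$. ∎

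## 4. The induction: base case and (H1)–(H4)

**Base case.** Fix $j_0$. All the hypotheses hold for $j_0\le j\le2j_0$ if $\lambda$ is small enough.

To see this, note that $a$, $\ell$, $r$, $\nu$, $q$ and each $\delta_n$ are continuous in $\lambda$ at a fixed level, since the transfer matrix is finite and primitive. At $\lambda=0$ we have $Z_n(A,B)=a=5\nu=q=1$. This gives (H5), and (H1) via (2.6).

For $|I|\le\tau$, the density of the steps in $I$ relative to simple random walk lies between $(1-\lambda)^{2\tau^2}$ and its reciprocal, uniformly in $N$. This gives (H2).

Hypothesis (H3) holds strictly at $\lambda=0$. This follows from the usual heat-kernel bound and from $|\frac15\sum_i\cos k_i|\le1-2|k|_*^2/(5\pi^2)$. Finally, $c_N^\tau\ge(1-\lambda)^{N\tau}c_N^{\tau/2}$ gives (H4).

**Set-up for the step.** Let $\tau=2^j$ with $j\ge2j_0$, and assume the hypotheses at all levels from $2^{j_0}$ to $\tau$. We prove them at level $T=2\tau$. The symbols $R,\nu,q,u$ without subscripts now refer to level $\tau$.

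Choose powers of two $K\in[j^{1/1000},2j^{1/1000})$ and $\rho\in(\frac12\tau j^{-10},\tau j^{-10}]$. Put
$$\sigma=\tau/K^2,\qquad \sigma'=\sigma/(2K).$$
The levels $\rho<\sigma'<\sigma$ have indices $j-O(\log j)$, so the hypotheses hold there. Lemmas 4 and 5 apply at level $\sigma$ to lengths between $\tau/K$ and $C\tau$. They apply at level $\sigma'$ to lengths between $\sigma/2$ and $C\tau$.

By (2.5), for $N\le200M\tau$ and levels $\sigma'\le\tau_1\le\tau_2\le\tau$,
$$P_N^{\tau_2}\le(1+j^{-0.7})P_N^{\tau_1},\qquad c_N^{\tau_1}\le(1+j^{-0.7})c_N^{\tau_2}. \tag{4.1}$$

### Proof of (H4)

Let $\tau<t-s\le T$. A sight at $(s,t)$ forces $w(t)-w(s)$ onto one of the five axes. By (3.1), (4.1) and Lemma 5 at level $\sigma$, its $P_N^\tau$-probability is at most $C(\nu\tau)^{-2}$, for every $N$. Jensen's inequality and (2.4) give
$$\log(c_N^\tau/c_N^T)\le C\lambda N\tau(\nu\tau)^{-2}\le Cj^{-4/5}N/\tau\le(j+1)^{-3/4}N/T .$$
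This is (H4). From now on (4.1) is also available for $\tau_2=T$.

### Proof of (H1)

**Bounding $Z_n^T$ for $n\le3MT$.** Suppose first that $n\ge M2^{j_0}$, and let $\tau_1\le\tau$ be the largest level with $M\tau_1\le n$. Then $n\le6M\tau_1$. By (2.4) and (2.5),
$$Z_n^T\le2Z_n^{\tau_1}\le2(a_{\tau_1}+1)\le6j^{1/2}. \tag{4.2}$$
For smaller $n$, comparison with level $2^{j_0}$ gives $Z_n^T\le2j_0\le j$.

**Bounding the minors.** Let $MT\le n\le3MT$. Cut $(0,n]$ into blocks $1,\dots,m$ of length $T$, the last possibly shorter. Let $1-b_i$ be the total weight of the sights $(s,t)$ of $\omega$ with $\sigma<t-s\le T$ and $t$ in block $i$. Then $b_i\in[0,1]$ depends only on blocks $i-1$ and $i$.

The interactions with $A$ and $B$ give factors $F_A,F'_B\in[0,1]$, which depend on the first and last $T$ steps respectively. Expanding $\prod_i(1-b_i)$ gives
$$Z_n^T(A,B)=\frac{c_n^\sigma}{\mu_T^n}\sum_{S\subset\{1,\dots,m\}}(-1)^{|S|}y_S(A,B),\qquad y_S(A,B)=E_n^\sigma\Big[F_AF'_B\prod_{i\in S}b_i\Big]\in[0,1].$$
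The prefactor is at most $2j$. Apart from its square, a minor equals
$$\sum_{S,S'}(-1)^{|S|+|S'|}\big[y_S(A,B)y_{S'}(A',B')-y_S(A,B')y_{S'}(A',B)\big]. \tag{4.3}$$
This sum has at most $4^{3M}$ terms, which we split into two groups.

*Terms with $|S|+|S'|\ge M/5$.* One of the two sets contains $M/40$ indices in $[3,m-2]$ at mutual distance at least $3$. Since $T\ge M\sigma$, Lemma 2 at level $\sigma$ applies to the corresponding pairs of blocks. By (4.1),
$$E_n^\sigma b_i\le1-c_n^T/c_n^\sigma\le j^{-0.7}.$$
Lemma 2 then gives $Q(b_i)\le j^{-1/2}$, and shows that each such term is $O(j^{-M/80})=O(j^{-1250})$.

*Terms with $|S|+|S'|<M/5$.* There is a smallest $i\in[2,m-2]$ with $i,i+1\notin S\cup S'$. Neither integrand depends on block $i$. Summing over that block produces the kernel $Z_T^\sigma$, which we replace by its rank-one limit. Since $T/\sigma=2K^2$, hypothesis (H1) at level $\sigma$ gives
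$$y_S(A,B)=x_{i,S_-}(A)\,x'_{i,S_+}(B)+O(j^{-2000})$$
for suitable functions $x,x'$. Here $S_-$ and $S_+$ are the parts of $S$ to the left and right of $i$. The same formula holds for $S'$.

Exchanging $S_+$ with $S'_+$ is an involution that preserves $i$ and $|S|+|S'|$. Up to $O(j^{-2000})$, it matches the first product in (4.3) with the second. These terms therefore cancel to that accuracy.

**Conclusion.** We have shown that $\Gamma_n^T\le j^{-1200}$. By (2.3), $|Z_n^T/a_T-1|\le j^{-1000}$, so (4.2) gives $a_T\le12j^{1/2}$. Applying (2.3) again gives (2.6) at level $T$. For $n\ge MT$ we then have $Z_n^T\le a_T+1\le j$. This proves (H1).

### Proof of (H2)

By (3.1) at level $T$ and (4.1), it suffices, up to a factor $1+o(1)$, to bound the moments at level $\sigma$. Apply Lemma 3 there with $h=2K^2$, noting that $R_\sigma h^{1/2}\le R_T$. For $|I|\le T$ this gives
$$\|\operatorname{diam}I\|_p\le(1+o(1))C_1R_T\le C_0R_T,\qquad E|w(I)|^2\le(2+o(1))R_T^2 .$$

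### Proof of (H3)

The first assertion follows from (4.1) and Lemma 4 at level $\sigma$, with empty boundary words.

For the second, let $|I|=T$ and write $E^T_\infty|\chi(k)|=E^T_\infty[Fe^{ik\cdot w(I)}]$. Here $|F|\le1$, and $F$ depends only on the $T$ steps on either side of $I$. By Lemma 1 and (4.1), we may replace $P^T_\infty$ by $P_N^\sigma$ with error $o(1)$, where $N=(2M+3)T$ and $I$ is in the middle.

Now condition on the steps outside $I$. Lemmas 4 and 5 bound the result by $e^{-\nu_\sigma T|k|_*^2/2}+o(1)$. Since $\nu_\sigma T\ge(1-o(1))R_T^2/10$, this is less than $1/2$ for $|k|_*\ge10/R_T$.

It remains to prove (H5), which takes the next two sections.

## 5. The first collision

Let $N\in\{100M\tau,200M\tau\}$ and $o=N/2$. Under $\mathbb P$, let $\omega,\omega'$ be independent words with law $P_N^\sigma$. There are three families of *indices*, and each index is marked independently with probability $\lambda$.

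- A *self index* of $\omega$ is a pair $0\le s<t\le N$ with $t-s>\sigma$. It is a *collision* if it is marked and is a sight. Its *times* are $s,t$, and its *support* is $(s,t]$.
- Self indices of $\omega'$ are defined in the same way.
- A *cross index* is an integer pair $(s,t)\in[-T,T]^2$. It is a collision if it is marked, $\omega'_{o+t}=e_1$, and
$$[w(o+s)-w(o)]-[w'(o+t)-w'(o)]\in\mathbb Ze_1 .$$
Its times are $o+s$ in $\omega$ and $o+t$ in $\omega'$. Its support consists of the steps between $o$ and these times in the respective words.

Let $H$ be the event that neither word has a self collision with $t-s\le\tau$, and put $\mathbb P^\tau=\mathbb P(\cdot\mid H)$. By (4.1), $\mathbb P(H)=1-O(j^{-0.7})$. Under $\mathbb P^\tau$ the words are independent with law $P_N^\tau$, and the marks not used by $H$ remain independent.

Let $G_m$ be the event that $\omega'_o=e_1$ and there is no cross collision $z\prec0$ with $|z|\le m$. This is the event $F^m_{e_1}$, centred at $o$. Define two regions, the first consisting of self indices of $\omega$ and the second of cross indices:
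$$\mathcal R_s=\{(s,t):\tau<t-s\le T\},\qquad \mathcal R_\times=\{z\prec0:\tau<|z|\le T\}.$$
Let $\mathcal B_s$ and $\mathcal B_\times$ be the events that these regions contain a collision. Write $n_z=t-s$ for a self index and $n_z=|s|+|t|$ for a cross index. Finally put
$$\Sigma_s=\sum_{z\in\mathcal R_s}n_z^{-2},\qquad \Sigma_\times=\sum_{z\in\mathcal R_\times}n_z^{-2},\qquad \varepsilon=j^{-1}K^{-1/10}.$$

**Proposition 7.**
$$\mathbb P^\tau(\mathcal B_s)=u\Sigma_s+O(\varepsilon), \tag{5.1}$$
$$\mathbb E^\tau\big[|w(N)|^2;\mathcal B_s\big]=u\sum_{z\in\mathcal R_s}\frac{5\nu N-4\nu n_z}{n_z^2}+O(R^2K^{1/20}\varepsilon), \tag{5.2}$$
$$\mathbb P^\tau(G_\tau\cap\mathcal B_s)=\frac q{10}\big(u\Sigma_s+O(\varepsilon)\big),\qquad \mathbb P^\tau(G_\tau\cap\mathcal B_\times)=\frac q{10}\Big(\frac u5\Sigma_\times+O(\varepsilon)\Big), \tag{5.3}$$
$$\mathbb P^\tau(G_\tau\cap\mathcal B_s\cap\mathcal B_\times)=O(q\varepsilon). \tag{5.4}$$

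*Proof.* We work under $\mathbb P$ until the last step, and treat three cases together:
$$(\mathcal R,W,\gamma)=(\mathcal R_s,\text{the sure event},1),\qquad(\mathcal R_s,G_\rho,q/10),\qquad(\mathcal R_\times,G_\rho,q/10).$$
Call an error *negligible* if it is $O(\gamma\varepsilon)$. By (2.4), an error $O(j^{-3/2})$ is negligible. Put $\zeta=\lambda(\nu\tau)^{-2}$. Then
$$\tau^2\zeta\le Cj^{-4/5},\qquad \tau^2q\zeta\le C/j,\qquad \gamma q\ge cj^{-2/5}. \tag{5.5}$$

Let $\mathcal C_z$ be the event that $z$ is a collision. Let $\mathcal E_z$ be the event that $z$ is the $\prec$-first collision in $\mathcal R$.

Call $z\in\mathcal R$ *$b$-regular* if it is at distance more than $b$ from $\mathbb Z^2\setminus\mathcal R$ and its times are at distance more than $b$ from $0$, $o$ and $N$. For $b\ge1$, all but $O(b\tau)$ indices of $\mathcal R$ are $b$-regular. The *core* is the set of $(2\tau/K)$-regular indices.

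**Step 1: one collision.** For $z\in\mathcal R$, consider the $\sigma$-windows at the two times of $z$ and at time $o$ in both words, truncated to $(0,N]$ if necessary. Let $E$ depend only on these windows and on marks other than that of $z$. Then
$$\mathbb P(E\cap\mathcal C_z)\le C\zeta\,(\mathbb P(E)+j^{-10}). \tag{5.6}$$
Indeed, the support of $z$ contains an interval of length at least $\tau/3$ that avoids the windows. Given all other steps, a collision forces its displacement into at most five lines. Apply Lemma 5 at level $\sigma$.

For a self index and $\theta\ge1/j$, the same argument with $O(\theta R)$ points in place of the lines gives
$$\mathbb P\big(E\cap\mathcal C_z,\ |w(t)-w(s)|\le\theta R\big)\le C\theta\zeta\,(\mathbb P(E)+j^{-10}). \tag{5.7}$$

**Step 2: two collisions.** Call an index *long* if its support contains an interval of length $\sigma$. Call two long indices *separated* if the support of one contains an interval $I$ of length $\sigma/2$ disjoint from the support of the other. We claim that
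$$\sum_{z,z'\text{ separated}}\mathbb P(\mathcal C_z\cap\mathcal C_{z'})\le C\tau^4\lambda^2(\nu\sigma)^{-4}\le CK^8j^{-8/5}\le j^{-3/2}. \tag{5.8}$$

By (4.1) we may pass to level $\sigma'$. For each index, retain only its mark and the condition that the relevant displacement lies on an axis. Suppose that $I$ lies in the support of $z$, and condition on the word that does not contain $I$. The condition for $z'$ then depends only on steps on one side of $I$.

The last assertion of Lemma 5 extracts a factor $C(\nu\sigma)^{-2}$ for $z$. It leaves the probability of the condition for $z'$, possibly in a shorter word. Since $z'$ is long, Lemma 5 bounds this probability by $C(\nu\sigma)^{-2}$ as well. This proves (5.8).

*A core index $z$ is separated from every long index, except possibly those of its own family within distance $\sigma$.* Within one family, this follows by comparing endpoints. A core cross index has long support in both words, whereas a self index uses only one word. Self indices of different words have disjoint supports.

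The remaining case is a core self index $(s,t)$ and a cross index. The support of the latter in $\omega$ is a possibly empty interval $J$ with endpoint $o$, while $s,t$ are far from $o$. If $s<o<t$, then $(s,t]$ contains a long interval on a side of $o$ not covered by $J$. Otherwise, either $J$ misses $(s,t]$, or the $\sigma$ steps of $J$ next to $o$ do.

**Step 3: local events.** Recentre the walks at the two times of $z$, and recentre the marks at $z$. Let $F_z^m$ be the resulting event $\bigcup_eF_e^m$ if $z$ is a self index, and $F_{e_1}^m$ if $z$ is a cross index. Put $\beta=1$ in the first case and $\beta=1/10$ in the second. Let $\Delta_m$ be the sum of the diameters of the two $m$-windows of $z$.

If $z$ is $(\tau/j)$-regular, then
$$\mathbb P(W\cap F_z^\rho)=\beta\gamma q+O(j^{-0.7}),\qquad \mathbb P(\Delta_\rho>R/j)=O(j^{-0.7}). \tag{5.9}$$
To see this, apply Lemma 6 at the $O(\log j)$ levels from $\rho$ to $\sigma$. This replaces the joint law of the $\rho$-windows by their law at level $\rho$, with error $O(j^{-3/4}\log j)$. At level $\rho$, Lemma 1 shows that they are independent and stationary up to $O(j^{-80})$. By (H5), $q_\rho=q+O(j^{-0.7})$. The events $W$ and $F_z^\rho$ use disjoint marks, so the first claim follows. The second follows from (H2) at level $\rho$, since $R_\rho\le Rj^{-5}$.

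For a core index, Lemma 1 at level $\sigma$ gives $\mathbb P(F_z^\sigma)=\beta q_\sigma+O(j^{-80})$, and $q_\sigma=q+O(j^{-0.7})$. Since $F^\sigma_z\subset F^\rho_z$, and similarly for $G$,
$$\mathbb P(F_z^\rho\setminus F_z^\sigma)+\mathbb P(G_\rho\setminus G_\sigma)=O(j^{-0.7}). \tag{5.10}$$
Since $R_\sigma\le R/K$, hypothesis (H2) also gives
$$\mathbb P(\Delta_\sigma>RK^{-1/2})\le j^{-10}. \tag{5.11}$$
The same bound holds for the windows at $o$.

**Step 4: localising the first collision.** Let $\mathcal T_z^m$ be the event that $z$ is a collision and its family has no collision $z'\prec z$ with $|z'-z|\le m$. For cross indices, $\mathcal T_z^m=\mathcal C_z\cap F_z^m$.

For self indices the same identity holds on $\{|w(t)-w(s)|>\Delta_m\}$. Indeed, suppose that $(s,t)$ is a sight with $\omega_t=e$. On this event, $w(s')-w(t')$ has positive $e$-component whenever $|s'-s|,|t'-t|\le m$. So $(s',t')$ is a sight exactly when $\omega_{t'}=e$ and $w(s')-w(t')\in\mathbb Ze$.

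Let $z$ be $(\tau/j)$-regular. Then $\mathcal E_z\subset\mathcal T_z^\rho$. By (5.6), (5.7) with $\theta=1/j$, and (5.9),
$$\mathbb P\big(\mathcal E_z\setminus(\mathcal C_z\cap F_z^\rho)\big)\le C\zeta j^{-0.7},\qquad \mathbb P(W\cap\mathcal E_z)\le C\zeta\gamma q. \tag{5.12}$$
Each of the $O(\tau^2/j)$ other indices is a collision with probability $O(\zeta)$. Hence
$$\sum_{z\notin\text{core}}\mathbb P(W\cap\mathcal E_z)\le C\tau^2\zeta\,(j^{-1}+\gamma q/K), \tag{5.13}$$
which is negligible.

For a core index, (5.6), (5.7) with $\theta=K^{-1/2}$, and (5.9)–(5.11) give
$$\mathbb P\big((W\cap\mathcal C_z\cap F_z^\rho)\setminus\mathcal T_z^\sigma\big)\le C\zeta\,(j^{-0.7}+\gamma qK^{-1/2}).$$
On $\mathcal T_z^\sigma\setminus\mathcal E_z$ there is a second collision separated from $z$. Combining these facts with (5.5), (5.8) and (5.12), we get
$$\sum_{z\in\text{core}}\mathbb P\Big(W\cap\big(\mathcal E_z\,\triangle\,(\mathcal C_z\cap F_z^\rho)\big)\Big)=O(\gamma\varepsilon). \tag{5.14}$$

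**Step 5: the Gaussian computation.** Fix a core index $z$. Condition on the $\sigma$-windows of Step 1 and on all marks except that of $z$. This determines $W\cap F_z^\rho$. The remaining intervals have length at least $\tau/K$ and are conditionally independent.

By (5.11) and Lemma 5, outside an event of probability $O(j^{-10})$, all windows have diameter at most $RK^{-1/2}$ and all remaining intervals have good boundary words. The exceptional event is determined by the windows, so (5.6) lets us discard it.

On $F_z^\rho$, a marked $z$ is a collision exactly when a signed sum of one or two of the remaining displacements, shifted by $O(RK^{-1/2})$, lies in a prescribed set. This set is a half-axis for a self index and a full axis for a cross index. The intervals involved have total length $n_z-O(\sigma)$, and one of them has length at least $\tau/3$.

Replace the laws of all remaining displacements, one at a time, by the lattice Gaussians of Lemma 4. For the interval of length at least $\tau/3$, use the line estimate in (3.4). For each other interval, use the total variation estimate, together with the bound $C(\nu\tau)^{-2}$ for the long interval to hit a line. The total error is $O(K^{-1/10}(\nu\tau)^{-2})$.

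The Gaussian sums are Riemann sums, in which the factor $2$ in $g_n$ compensates for parity. Also $\nu_\sigma=\nu(1+O(j^{-0.7}))$. The conditional probability of $\mathcal C_z$ is therefore $1+O(K^{-1/10})$ times
$$\frac{\lambda}{2(2\pi\nu n_z)^2}\quad\text{(self index)},\qquad \frac{\lambda}{(2\pi\nu n_z)^2}\quad\text{(cross index)}.$$
Using (5.9) and the definition of $u$, we obtain
$$\mathbb P(W\cap\mathcal C_z\cap F_z^\rho)=\big(1+O(K^{-1/10})\big)\frac{\gamma u}{n_z^2}\times\begin{cases}1&\text{(self index)},\\ 1/5&\text{(cross index)}.\end{cases} \tag{5.15}$$

For (5.2), make the same replacement with the bounded weight $\Psi=\min(|w(N)|^2,R^2K^{1/20})$. In the Gaussian model, the displacement over $(s,t]$ is conditioned to lie on a half-axis, so it has second moment $\nu n_z$. The rest of the displacement is independent and centred, with second moment $5\nu(N-n_z)$. Hence
$$\mathbb E[\Psi;\mathcal C_z\cap F_z^\rho]=\frac u{n_z^2}\big(5\nu N-4\nu n_z+O(R^2K^{-1/20})\big). \tag{5.16}$$
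The truncation is harmless, because Lemma 3 gives $\mathbb E(|w(N)|^2-\Psi)\le R^2j^{-10}$.

Sum (5.15) and (5.16) over the core, and use (5.13) and (5.14). This proves (5.1)–(5.3) with $\mathbb P$ in place of $\mathbb P^\tau$ and $G_\rho$ in place of $G_\tau$.

**Step 6: return to level $\tau$.** By (5.6) and (5.10), replacing $G_\rho$ by $G_\sigma$ costs $O(\tau^2\zeta j^{-0.7})$, which is negligible.

By (5.13) we may assume that the first collision lies in the core. If $H$ fails, or if $G_\sigma\setminus G_\tau$ occurs, there is then a second collision separated from it. By (5.8), we may insert $H$ and replace $G_\sigma$ by $G_\tau$ at negligible cost. For (5.2), this cost is multiplied by $\sup\Psi$. Dividing by $\mathbb P(H)$ proves (5.1)–(5.3).

Finally, a core self collision is separated from every collision in $\mathcal R_\times$. So (5.13) and (5.8) also give (5.4). ∎

## 6. The flow, and the proof of (H5)

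Put $\eta=1/20000$, so that $K^{1/20}\varepsilon\le j^{-1-\eta}$. Elementary summation gives
$$\Sigma_s=\frac N{2\tau}-\log2+O(\tau^{-1}),\qquad \sum_{z\in\mathcal R_s}n_z^{-1}=N\log2-\tau+O(1),\qquad \Sigma_\times=2\log2+O(\tau^{-1}).$$

**The amplitude.** We have $c_N^T/c_N^\tau=1-\mathbb P^\tau(\mathcal B_s)$. By (H1) at both levels and (5.1),
$$N\log\frac{\mu_T}{\mu_\tau}+\log\frac{a_T}{a_\tau}=-u\Big(\frac N{2\tau}-\log2\Big)+O(\varepsilon).$$
Using the two values of $N$ to eliminate the linear term gives
$$\log(a_T/a_\tau)=u\log2+O(j^{-1-\eta}). \tag{6.1}$$

**The diffusivity.** Lemma 3 at level $\sigma$, (4.1) and Cauchy–Schwarz give $v_N^\tau=5\nu N+O(R^2/K)$. Conditioning on the complement of $\mathcal B_s$ turns $P_N^\tau$ into $P_N^T$. By (5.1) and (5.2),
$$v_N^T-v_N^\tau=\frac{v_N^\tau\,\mathbb P^\tau(\mathcal B_s)-\mathbb E^\tau[|w(N)|^2;\mathcal B_s]}{1-\mathbb P^\tau(\mathcal B_s)}=4\nu u(N\log2-\tau)+O(R^2j^{-1-\eta}).$$
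Subtract the identities for the two values of $N$ and apply (3.3) at both levels. This is allowed at level $T$ because Lemma 3 needs only (H1) and (H2). We get
$$\log(\nu_T/\nu_\tau)=\tfrac45u\log2+O(j^{-1-\eta}). \tag{6.2}$$

**The factor $q$.** Let $\mathcal B_s'$ be the analogue of $\mathcal B_s$ for $\omega'$, and put $b=\mathbb P^\tau(\mathcal B_s)=O(1/j)$. Note that $G_T=G_\tau\setminus\mathcal B_\times$. By Lemma 1 at both levels, up to errors $O(j^{-80})$,
$$\frac{q_\tau}{10}=\mathbb P^\tau(G_\tau),\qquad \frac{q_T}{10}=\frac{\mathbb P^\tau\big(G_\tau\setminus(\mathcal B_\times\cup\mathcal B_s\cup\mathcal B_s')\big)}{(1-b)^2}.$$
The proof of Proposition 7 applies verbatim to $\mathcal B_s'$. By independence, $\mathbb P^\tau(\mathcal B_s\cap\mathcal B_s')=b^2=O(q\varepsilon)$. By inclusion–exclusion, the numerator is therefore
$$\frac q{10}\Big(1-2b-\tfrac25u\log2+O(\varepsilon)\Big).$$
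The term $2b$ cancels against the denominator, so
$$\log(q_T/q_\tau)=-\tfrac25u\log2+O(j^{-1-\eta}). \tag{6.3}$$
Since $u\le C/j$, equations (6.2) and (6.3) give the first part of (H5).

**Closing the induction.** At level $\tau=2^j$, write $u_j=u_\tau$ and define
$$\bar u_j=\frac{\kappa\lambda}{2\Lambda(\tau)},\qquad Y_j=\Big(\log\frac{a_\tau}{\Lambda(\tau)^{1/2}},\ \log\frac{5\nu_\tau}{\Lambda(\tau)^{2/5}},\ \log\big(q_\tau\Lambda(\tau)^{1/5}\big)\Big).$$
We have $\bar u_j\le1/j$ and $\log(\Lambda(T)/\Lambda(\tau))=2\bar u_j\log2+O(j^{-2})$. So (6.1)–(6.3) become
$$Y_{j+1}-Y_j=\big(1,\tfrac45,-\tfrac25\big)(u_j-\bar u_j)\log2+O(j^{-1-\eta}). \tag{6.4}$$

By the choice of $\kappa$, the quantity $x_j=\log(u_j/\bar u_j)$ equals $Y_j^{(3)}-2Y_j^{(2)}$. Thus
$$x_{j+1}=x_j-2(u_j-\bar u_j)\log2+O(j^{-1-\eta}).$$
The difference $u_j-\bar u_j$ has the sign of $x_j$. By (H5) at level $\tau$, its modulus is at most $8|x_j|/j$. Hence
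$$|x_{j+1}|\le|x_j|-2|u_j-\bar u_j|\log2+Cj^{-1-\eta}.$$
This inequality and (6.4) hold at every step of the induction from $2j_0$ to $j$. Summing the inequality bounds $\sum_i|u_i-\bar u_i|$. Inserting that bound in (6.4) gives
$$\sum_{i=2j_0}^j|Y_{i+1}-Y_i|\le C\big(|Y_{2j_0}|+j_0^{-\eta}\big). \tag{6.5}$$

For fixed $j_0$, we have $Y_{2j_0}\to0$ as $\lambda\to0$. Choose first $j_0$ large and then $\lambda$ small, both independently of $j$. Then (6.5) gives $|Y_{j+1}|\le\log2$. This is the rest of (H5), and the induction is complete.

By (6.5), $Y_j$ converges. Hence there are $A_\lambda,D_\lambda\in(0,\infty)$ such that
$$a_\tau\sim A_\lambda\Lambda(\tau)^{1/2},\qquad 5\nu_\tau\sim D_\lambda\Lambda(\tau)^{2/5}. \tag{6.6}$$
As $\lambda\to0$ we may take $j_0$ arbitrarily large, so (6.5) also shows that $A_\lambda,D_\lambda\to1$.

## 7. Proof of the theorem

Given a large $n$, choose $\tau=2^j$ with $\tau/2<n\le\tau$, and let $\sigma=\tau/K^2$ as before. Then $\mathsf P_n=P_n^\tau$, $n/\sigma\to\infty$, and $\Lambda(\sigma)\sim\Lambda(n)$. By (4.1),
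$$\mathsf P_n\le(1+o(1))P_n^\sigma. \tag{7.1}$$
In particular, the total variation distance between these two measures tends to zero.

**Part 1.** By (2.5), $c_n\sim c_n^\sigma$. Letting the upper level in (2.5) tend to infinity gives $\mu_\sigma^n\sim\mu^n$. By (H1), $c_n^\sigma\sim a_\sigma\mu_\sigma^n$. Now use (6.6).

**Part 2.** By Lemma 3, $E_n^\sigma|w(n)|^2\sim5\nu_\sigma n$, and $|w(n)|/\sqrt{\nu_\sigma n}$ is bounded in $L^p(P_n^\sigma)$. So (7.1) transfers the asymptotics of the second moment to $\mathsf P_n$. Use (6.6) again.

**Part 3.** By (7.1) and (6.6), it suffices to treat $w(\lfloor nt\rfloor)/\sqrt{\nu_\sigma n}$ under $P_n^\sigma$.

Fix $0=t_0<\dots<t_m=1$, and condition on the $\sigma$-windows at the times $\lfloor nt_i\rfloor$ for $0<i<m$. By (H2) and Lemma 5, with probability tending to one these windows have diameter $o(\sqrt{\nu_\sigma n})$ and all remaining intervals have good boundary words. The remaining displacements are conditionally independent, and Lemma 4 shows that they are asymptotically Gaussian. The finite-dimensional distributions therefore converge to those of standard Brownian motion.

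For tightness, fix $m$ and divide $(0,n]$ into $m$ nearly equal intervals $I_i$. By (3.2), for every $b>0$,
$$\limsup_{n\to\infty}P_n^\sigma\Big(\max_i\operatorname{diam}I_i>b\sqrt{\nu_\sigma n}\Big)\le Cb^{-p}m^{1-p/2}.$$
The right side tends to zero as $m\to\infty$. This proves tightness, and hence Part 3.

**Part 4.** For $y\in\mathbb Z^4$ let $\bar G(y)=\sum_{x_1\in\mathbb Z}G(x_1,y)$. Use the two centres $0$ and $e_1$ in the supremum defining $\mathsf B$, together with the symmetry of $G$. This gives
$$10\,\mathsf B\ge\sum_{x\in\mathbb Ze_1}(G*G)(x)=\sum_{y\in\mathbb Z^4}\bar G(y)^2 .$$

In the rest of this proof, constants may depend on $\lambda$. Let $L$ be large, and let $n$ range between $L^2(\log L)^{-2/5}$ and twice that value. By Part 3, the projection of $w(n)$ to $\mathbb Z^4$ lies in $\{L\le|y|<2L\}$ with probability at least $c$. By Part 1, $c_n\mu^{-n}\ge c(\log L)^{1/2}$.

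So $\bar G$ has mass at least $cL^2$ on this annulus, which has $O(L^4)$ points. By Cauchy–Schwarz, the annulus contributes at least a positive constant to $\sum_y\bar G(y)^2$. Summing over dyadic $L$ gives $\mathsf B=\infty$. ∎
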